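\documentclass[twoside,10pt,a4paper]{amsart}
\usepackage{amssymb,amsthm}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\stmod}{stmod}
\DeclareMathOperator{\Ho}{Ho}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\colim}{colim}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\op}{\mathrm{op}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

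\begin{document}

\title[Rigidity of stable module categories]{Secondary multiplication and the rigidity\\ of stable module categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be an algebraically closed field of characteristic $p$ and let $G$ be a finite group. The class $\gamma_G$ of Benson, Krause and Schwede, like all higher operations in Tate cohomology, is defined by means of a chain level model of the stable module category $\stmod(kG)$. We show that the tensor triangulated category $\stmod(kG)$ has only one $k$-linear symmetric monoidal model, provided that $p^2$ divides $|G|$ and that $p$ is odd or $G$ is a $2$-group. Two models are compared by means of a single matric Massey product.

It follows that, for every finite group and every prime, the tensor triangulated category $\stmod(kG)$ determines the Sylow $p$-subgroup of $G$. For odd $p$ it also determines the $p$-completed classifying space.
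\end{abstract}
\maketitle

\section{Introduction}

We begin with a theorem of Benson, Krause and Schwede about the modules over Tate cohomology that come from representations.

\begin{theorem}[\cite{BKS}]\label{bks}
To a field $k$ and a finite group $G$ one can attach a class $\gamma_G\in H\!H^{3,-1}\hat H^*(G)$ whose image in $\Ext^{3,-1}_{\hat H^*(G)}(X,X)$ vanishes precisely for those graded modules $X$ which are direct summands of some $\hat H^*(G,M)$.
\end{theorem}

Langer \cite{Langer} computed this secondary multiplication for $Q_8$ and decided when it vanishes for abelian $p$-groups. The two sides of Theorem~\ref{bks} are of a different nature. Realisability refers only to the stable module category. The class $\gamma_G$ is computed in a chain level model of that category, and it is the first member of an infinite hierarchy of higher products and power operations. Already $\gamma_G$ can be non-zero while all its images vanish; this happens for the generalised quaternion groups of order at least $16$ \cite{Langer2}.

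So one would like to know how much of this hierarchy is dictated by the stable module category, and how much depends on the model. For the stable homotopy category, the corresponding question is answered by Schwede's rigidity theorem \cite{Schwede}. Our main result is a rigidity theorem for the stable module category with its tensor product.

\begin{theorem}\label{main}
Let $k$ be an algebraically closed field of characteristic $p$, and let $G$ be a finite group of order divisible by $p^2$. Suppose that $p$ is odd or that $G$ is a $2$-group. Let $\C$ be a $k$-linear symmetric monoidal stable $\infty$-category whose homotopy category is equivalent to $\stmod(kG)$ as a $k$-linear tensor triangulated category. Then $\C$ is equivalent to the stable module $\infty$-category of $G$, as a $k$-linear symmetric monoidal $\infty$-category.
\end{theorem}

In particular, the endomorphisms of the unit of $\C$ form an $E_\infty$-algebra equivalent to the Tate cochain algebra of $G$. Hence $\gamma_G$, the whole $A_\infty$-structure and all power operations are independent of $\C$, up to one automorphism of $\hat H^*(G)$. The proof also recovers group theory from the stable module category.

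\begin{corollary}\label{tannaka}
Let $k$ be algebraically closed of characteristic $p$. Let $G$ and $H$ be arbitrary finite groups such that $\stmod(kG)\simeq\stmod(kH)$ as $k$-linear tensor triangulated categories.
\begin{itemize}
\item[(i)] The Sylow $p$-subgroups of $G$ and $H$ are isomorphic. In particular, $G\cong H$ if both are $p$-groups.
\item[(ii)] If $p$ is odd, then $BG^\wedge_p\simeq BH^\wedge_p$. In particular, $G$ and $H$ have isomorphic fusion systems at $p$.
\end{itemize}
\end{corollary}

The tensor product cannot be omitted from (i), since non-isomorphic $2$-groups can have isomorphic group algebras \cite{GMR}. The assumption on $|G|$ cannot be omitted from Theorem~\ref{main}, see \S\ref{ordertwo}. For $p=2$ we do not settle whether the theorem extends beyond $2$-groups; the difficulty is explained in Remark~\ref{remtwo}.

Let us compare this with earlier work. Models of triangulated categories are not unique in general. Schlichting's example \cite{Schlichting} gives a second, non-linear model for $\stmod(\F_2C_2)$, and there are linear examples as well, see \cite{RSV}. Muro \cite{Muro} proved that dg enhancements over a perfect field are unique for categories with finitely many indecomposable objects. This involves no tensor product and covers the groups with cyclic Sylow $p$-subgroups. For a general self-injective algebra, Rickard and Rouquier \cite{RR} recover the associated graded algebra from the stable category and its simple modules. Uniqueness of symmetric monoidal models was studied in chromatic homotopy theory by Balchin, Roitzheim and Williamson \cite{BRW}. We know of no earlier uniqueness theorem for the stable module category of a group of wild representation type.

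Our proof relies on Mandell's presentation of cochain algebras \cite{Mandell}, on Balmer's description of restriction as a separable extension \cite{Balmer}, on Ramzi's lifting theorem for separable algebras \cite{Ramzi}, and on Mathew's descent to elementary abelian subgroups \cite{Mathew}.

The rest of this section fixes the definitions. In \S\ref{sspaces} we show that a Tate cochain algebra remembers a classifying space, functorially. In \S\ref{spgroups} we prove that an arbitrary model, restricted to a $p$-subgroup, is the standard model of some $p$-group. This produces a diagram of classifying spaces, which we identify in \S\ref{ssecondary} by computing a matric Massey product. The main theorem is deduced in \S\ref{sproof}.

\subsection{Notation and conventions}
From now on, $k$ is algebraically closed of characteristic $p>0$. Modules over group algebras are finite dimensional, and complexes are graded cohomologically. An \emph{algebra} is an $E_\infty$-algebra over $k$, and $\Map(R,R')$ is the space of algebra maps. For a space $Y$ we write $C^*Y$ for the algebra of cochains with coefficients in $k$. Diagrams, limits and colimits are understood in the sense of $\infty$-categories. The mapping complexes of a $k$-linear stable $\infty$-category are denoted by $\hom$, and the unit of a tensor product by $\one$.

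\subsection{Models}\label{models}
\begin{definition}
A \emph{model for $G$} is a small stable symmetric monoidal $\infty$-category $\C$, with tensor product exact in each variable, together with an exact symmetric monoidal functor $\Perf(k)\to\C$ and a $k$-linear equivalence of tensor triangulated categories $\Ho\C\simeq\stmod(kG)$.
\end{definition}

An equivalence of models is a symmetric monoidal equivalence under $\Perf(k)$. As usual in rigidity theorems, it need not be compatible with the chosen equivalences of homotopy categories. Every model is idempotent complete and all its objects are dualisable, because these properties can be checked in the homotopy category.

The \emph{standard model} $\St(G)$ is the Verdier quotient of $\Rep(G)=\Fun(BG,\Perf(k))$ by the thick subcategory generated by $kG$. The endomorphism algebras of the units of $\Rep(G)$ and $\St(G)$ are $C^*BG$ and the Tate cochain algebra $k^{tG}$. As an associative algebra, $k^{tG}$ is equivalent to the endomorphism dga of a complete resolution of $k$, from which $\gamma_G$ is computed. If $p$ divides $|G|$, then $C^*BG\to k^{tG}$ is an isomorphism on $H^n$ for all $n\geq0$.

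For any idempotent complete $k$-linear stable symmetric monoidal $\C$, put $R=\hom(\one,\one)$. There is a natural symmetric monoidal functor
\begin{equation}\label{unitgen}
\Perf(R)\longrightarrow\C,
\end{equation}
which is an equivalence onto the thick subcategory generated by $\one$. If $P$ is a $p$-group, then \eqref{unitgen} is an equivalence for $\C=\Rep(P)$ and for every model for $P$.

\subsection{Permutation algebras}
A commutative ring object is called \emph{separable} if its multiplication has a section as a map of bimodules. We use the following result of Ramzi; for (ii) see also \cite{DS}.

\begin{theorem}[\cite{Ramzi}]\label{ramzi}
Let $\C$ be an idempotent complete stable symmetric monoidal $\infty$-category.
\begin{itemize}
\item[(i)] Passage to the homotopy category is an equivalence from the $\infty$-category of separable commutative algebras in $\C$ to the ordinary category of separable commutative ring objects in $\Ho\C$.
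\item[(ii)] For such an algebra $A$, the functor $\Ho\Mod_A(\C)\to\Mod_A(\Ho\C)$ is a symmetric monoidal equivalence.
\end{itemize}
\end{theorem}

Let $\C$ be a model for $G$. For a finite $G$-set $X$, the ring $k^X$ of functions on $X$ is separable in $\stmod(kG)$. By (i), these rings lift in an essentially unique way to a contravariant functor $X\mapsto A_X$ with values in commutative algebras in $\C$. It takes disjoint unions to products and products to tensor products, since it does so in $\Ho\C$. We put
\[ \C_X=\Mod_{A_X}(\C),\qquad R_X=\hom(\one,A_X). \]
Then $R_X$ is the endomorphism algebra of the unit of $\C_X$, and $H^*R_{G/H}=\hat H^*(H)$.

\begin{proposition}\label{subgroup}
For every subgroup $H\leq G$, the category $\C_{G/H}$ is a model for $H$.
\end{proposition}
\begin{proof}
By \cite{Balmer}, coinduction identifies $\stmod(kH)$ with the tensor category of $k^{G/H}$-modules in $\stmod(kG)$, and restriction corresponds to extension of scalars. Together with Theorem~\ref{ramzi}(ii), this gives a $k$-linear tensor equivalence $\Ho\C_{G/H}\simeq\stmod(kH)$ commuting with suspension. On both sides, the forgetful functor and extension of scalars are exact. By separability, every triangle of modules is a direct summand of the triangle extended from its underlying triangle. So on both sides a triangle is exact if and only if its underlying triangle is.
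\end{proof}

\subsection{Matric Massey products}
Let $W\xrightarrow{u}X\xrightarrow{a}Y\xrightarrow{b}Z$ be maps in a triangulated category with $au=0$ and $ba=0$. Choose an exact triangle
\[ Y[-1]\longrightarrow K\longrightarrow X\xrightarrow{\ a\ }Y. \]
Then $u$ lifts to some $\tilde u\colon W\to K$, and $b[-1]$ extends to some $\tilde b\colon K\to Z[-1]$. The set of all composites $\tilde b\tilde u$ is denoted by $\langle b,a,u\rangle$. It is a coset of
\begin{equation}\label{indet}
b[-1]\circ\Hom(W,Y[-1])+\Hom(X,Z[-1])\circ u
\end{equation}
in $\Hom(W,Z[-1])$, and it depends only on the triangulated category. In our application $a$ and $b$ will be matrices of maps between permutation modules.

\subsection{The Frobenius operation}\label{frob}
The cohomology of an algebra $R$ carries natural power operations \cite{May}. We only need the one of degree zero, usually called $P^0$ or $Sq^0$, and we denote it by
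\[ \phi\colon H^nR\longrightarrow H^nR. \]
It is additive, it satisfies $\phi(\lambda x)=\lambda^p\phi(x)$ for $\lambda\in k$, and it vanishes for $n<0$. If $Y$ is a space of finite type, then $\phi$ is bijective on $H^n(Y;k)$, and its fixed points are $H^n(Y;\F_p)$.

We will use two standard facts about such a semilinear operator $\phi$ on a finite dimensional $k$-vector space $V$. First, $1-\phi$ is surjective. Second, $\phi$ is injective if and only if it is surjective, and in that case $V$ is spanned by fixed vectors.

\subsection{The group of order two}\label{ordertwo}
Here is an example in which $\phi$ tells two models apart. Let $p=2$, and let $\alpha_2$ be the kernel of Frobenius on the additive group $\mathbb{G}_a$. Both $C_2$ and $\alpha_2$ have Tate cohomology $k[t^{\pm1}]$ with $|t|=1$. This is a graded field, so in both cases the stable module category is the tensor triangulated category of finitely generated graded $k[t^{\pm1}]$-modules. Hence $\alpha_2$ gives a second model for $C_2$.

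For a finite group scheme, $H^1$ is the space of homomorphisms to $\mathbb{G}_a$, and $\phi$ acts on it by composition with Frobenius. So $\phi(t)\neq0$ for $C_2$, whereas $\phi(t)=0$ for $\alpha_2$. The two models are therefore not equivalent.

\section{Tate cochains and classifying spaces}\label{sspaces}

In this section we recover a space from the non-negative part of an algebra. Let $\mathcal{B}$ be the class of spaces equivalent to $BH^\wedge_p$ for some finite group $H$. Recall that $C^*(BH^\wedge_p)\simeq C^*BH$, and that $BH^\wedge_p\simeq BH$ if $H$ is a $p$-group \cite{BK}.

\begin{definition}
A \emph{geometric structure} on an algebra $R$ is a space $Y\in\mathcal{B}$ together with a map of algebras $f\colon C^*Y\to R$ which is an isomorphism on $H^n$ for all $n\geq0$.
\end{definition}

For example, $BG^\wedge_p$ gives a geometric structure on $k^{tG}$ if $p$ divides $|G|$. The triples $(Y,R,f)$ form an $\infty$-category. A morphism to $(Y',R',f')$ consists of a map $Y'\to Y$, a map $R\to R'$, and a homotopy between the two resulting maps $C^*Y\to R'$.

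\begin{theorem}\label{geometric}
The functor $(Y,R,f)\mapsto R$ is fully faithful. Thus geometric structures are unique, and a diagram of algebras each of which admits a geometric structure lifts uniquely to a diagram of triples.
\end{theorem}

\subsection{Cochains on Eilenberg--Mac\,Lane spaces}
Write $K_n=K(\Z/p,n)$ for $n\geq1$. We call a space \emph{$p$-finite} if it is connected, its homotopy groups are finite $p$-groups, and almost all of them vanish. Such a space is obtained from a point by finitely often passing to the fibre of a map to some $K_{n+1}$. The following statements are due to Mandell \cite{Mandell}; see \cite{Lurie} for the setting used here.
\begin{itemize}
\item[(M1)] The algebra $C^*K_n$ is obtained from the free algebra on a class $\iota$ of degree $n$ by killing $\iota-\phi(\iota)$. That is, evaluation on $\iota$ gives a natural fibre sequence
\[ \Map(C^*K_n,R)\longrightarrow\Omega^\infty(R[n])\xrightarrow{\ 1-\phi\ }\Omega^\infty(R[n]). \]
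\item[(M2)] If $Y$ is $p$-finite and $Y'$ is the fibre of a map $Y\to K_{n+1}$, then $C^*Y'\simeq C^*Y\otimes_{C^*K_{n+1}}k$.
\item[(M3)] If $Y$ is $p$-finite, then $Y\to\Map(C^*Y,k)$ is an equivalence.
\end{itemize}
On $\pi_i=H^{n-i}R$, the second map in (M1) induces $1-\phi$ again. This follows from the Cartan formula for $C^*(S^i)\otimes R$.

\begin{proposition}\label{artinschreier}
Suppose that $H^{n-1}R$ is finite dimensional. Then every $\phi$-fixed class in $H^nR$ is the image of $\iota$ under some map $C^*K_n\to R$. A map which sends $\iota$ to zero is homotopic to $C^*K_n\to k\to R$.
\end{proposition}
\begin{proof}
Both claims follow from the exact homotopy sequence of (M1), since $1-\phi$ is surjective on $H^{n-1}R$.
\end{proof}

\begin{proposition}\label{negative}
Let $R\to R'$ be an isomorphism on $H^n$ for all $n\geq0$. Then $\Map(C^*Y,R)\to\Map(C^*Y,R')$ is an equivalence for every $p$-finite space $Y$.
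\end{proposition}
\begin{proof}
In negative degrees, $1-\phi$ is the identity. So $R\to R'$ induces isomorphisms on the kernel and the cokernel of $1-\phi$ in every degree. By (M1), the map in question for $Y=K_{n+1}$ is an isomorphism on $\pi_i$ for $i\geq1$, at the base point given by the augmentation. By (M2), its loop map is the map for $Y=K_n$. This proves the claim for all $K_n$, and the general case follows by induction from (M2).
\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of Theorem~\ref{geometric}]
The space of morphisms from $(Y,R,f)$ to $(Y',R',f')$ is
\[ \Map(Y',Y)\times_{\Map(C^*Y,R')}\Map(R,R'). \]
It therefore suffices to show that both maps
\[ \Map(Y',Y)\longrightarrow\Map(C^*Y,C^*Y')\xrightarrow{\ f'_*\ }\Map(C^*Y,R') \]
are equivalences. Suppose first that $Y$ is replaced by a $p$-finite space. Then the first map is an equivalence by (M3), because $C^*Y'$ is the limit of the constant diagram $k$ indexed by $Y'$. The second is an equivalence by Proposition~\ref{negative}.

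A space $Y\in\mathcal{B}$ is the limit of a tower of $p$-finite spaces $Y_s$ with $\colim C^*Y_s\simeq C^*Y$; one takes Postnikov sections of the Bousfield--Kan tower \cite[Ch.~III]{BK}. The claim for $Y$ follows by passing to the limit.
\end{proof}

\section{The case of $p$-groups}\label{spgroups}

We now show that every model is standard on $p$-subgroups, for some $p$-group which remains to be identified.

\begin{theorem}\label{local}
Let $\C$ be a model for $G$, where $p^2$ divides $|G|$, and let $P\leq G$ be a non-trivial $p$-subgroup. Then there are a $p$-group $\pi$ of order $|P|$ and a geometric structure $C^*B\pi\to R_{G/P}$ such that extension of scalars
\[ \Rep(\pi)\simeq\Perf(C^*B\pi)\longrightarrow\Perf(R_{G/P})\simeq\C_{G/P} \]
induces an equivalence $\St(\pi)\simeq\C_{G/P}$.
\end{theorem}

In \S\ref{construction} and \S\ref{degreeone}, $\C$ denotes a model for a non-trivial $p$-group $P$, and $R=\hom(\one,\one)$. Thus $H^0R=k$ and $H^1R=\Hom(P,k)$, and every $H^nR$ is finite dimensional.

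\subsection{Construction of the group}\label{construction}
Let $\pi$ be a finite $p$-group and $f\colon C^*B\pi\to R$ a map of algebras. By \eqref{unitgen}, $f$ defines an exact symmetric monoidal functor $\Psi\colon\Rep(\pi)\to\C$.

\begin{proposition}\label{extone}
Suppose that $f$ is injective on $H^1$.
\begin{itemize}
\item[(i)] For all $k\pi$-modules $M,M'$, the map $\Ext^1_{k\pi}(M,M')\to\Hom(\Psi M,\Psi M'[1])$ is injective. It is bijective if $f$ is also surjective on $H^1$ and injective on $H^2$.
\item[(ii)] We have $|\pi|\leq|P|$.
\end{itemize}
\end{proposition}
\begin{proof}
(i) Let $D(M,M')$ be the cone of $\hom(M,M')\to\hom(\Psi M,\Psi M')$. Since $f$ is bijective on $H^0$ and injective on $H^1$, we have $H^0D(k,k)=0$. The additional assumption says that $H^1D(k,k)=0$. All composition factors of $M$ and $M'$ are trivial, so each of these vanishing statements carries over to $D(M,M')$.

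(ii) Choose a composition series $k=M_1\subset M_2\subset\dots\subset M_n=k\pi$. The socle of $k\pi$ is simple, so none of the sequences $0\to M_j\to M_{j+1}\to k\to0$ splits. We construct $kP$-modules $N_j$ of dimension $j$ with simple socle such that $N_j\cong\Psi M_j$ in $\stmod(kP)$. Put $N_1=k$. By (i), $\Psi$ takes the class of the $j$-th sequence to a non-zero element of $\Ext^1_{kP}(k,N_j)$. Let $N_{j+1}$ be the corresponding extension. It is stably isomorphic to $\Psi M_{j+1}$, and it has the same socle as $N_j$ because it does not split. In the end $N_n$ embeds in $kP$, so $n\leq|P|$.
\end{proof}

The use of $H^1$ and $H^2$ here and in the next proof is modelled on Stallings' theorem on central series \cite{Stallings}.

\begin{proposition}\label{recognition}
Suppose that $\phi$ is bijective on $H^1R$. Then there are a $p$-group $\pi$ of order $|P|$ and a geometric structure $f\colon C^*B\pi\to R$ such that $\Psi$ induces an equivalence $\St(\pi)\simeq\C$.
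\end{proposition}
\begin{proof}
Consider all pairs $(\pi,f)$ with $f$ injective on $H^1$. The trivial group provides one. By Proposition~\ref{extone}(ii), we can choose a pair with $|\pi|$ maximal.

We claim that $f$ is surjective on $H^1$. Otherwise there is a $\phi$-fixed class outside its image, since $H^1R$ is spanned by such classes. By Proposition~\ref{artinschreier}, this class comes from a map $C^*K_1\to R$. Together with $f$ we obtain a map
\[ C^*B(\pi\times\Z/p)=C^*B\pi\otimes C^*K_1\longrightarrow R \]
which is injective on $H^1$, contrary to maximality.

Next we claim that $f$ is injective on $H^2$. Its kernel is stable under $\phi$. If it is non-zero, then by \S\ref{frob} it contains a non-zero class $c\in H^2(\pi;\F_p)$. The fibre of $c\colon B\pi\to K_2$ is $B\tilde\pi$, for a central extension $\tilde\pi$ of $\pi$ by $\Z/p$. By Proposition~\ref{artinschreier}, the composite $C^*K_2\to C^*B\pi\to R$ factors through the augmentation. So (M2) shows that $f$ extends to $C^*B\tilde\pi$. As $c\neq0$, inflation $H^1(\pi;k)\to H^1(\tilde\pi;k)$ is bijective. Hence the extended map is injective on $H^1$, again contrary to maximality.

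By Proposition~\ref{extone}(i), $\Psi$ is now bijective on all groups $\Ext^1$. In particular,
\[ \Ext^1_{kP}(k,\Psi(k\pi))\cong\Ext^1_{k\pi}(k,k\pi)=0. \]
Since $P$ is a $p$-group, this means that $\Psi(k\pi)=0$ in $\stmod(kP)$. So $\Psi$ factors through a symmetric monoidal functor $\St(\pi)\to\C$. This functor is fully faithful, because $\Ext^1_{k\pi}(M,M')$ is the space of stable maps $M\to M'[1]$, and every object of $\St(\pi)$ has the form $M'[1]$. It is essentially surjective, because every $kP$-module is an iterated extension of copies of $k$.

It follows that $R\simeq k^{t\pi}$ under $C^*B\pi$, so $f$ is a geometric structure. Finally, the Grothendieck groups of $\stmod(k\pi)$ and $\stmod(kP)$ are cyclic of orders $|\pi|$ and $|P|$, so these orders agree.
\end{proof}

\subsection{The Frobenius operation in degree one}\label{degreeone}
The example in \S\ref{ordertwo} shows that the assumption of Proposition~\ref{recognition} can fail. We verify it for $|P|\geq p^2$ by comparing classes in $H^1R$ with the fundamental class of a circle.

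Let $N\neq1$ be a normal subgroup of $P$, and let $\sigma\in P/N$. Right translation by $\sigma$ is an automorphism of the $P$-set $P/N$, so it defines an action of $\Z$ on $A=A_{P/N}$. Let $A^\sigma$ be the algebra of homotopy fixed points, and put $R^\sigma=\hom(\one,A^\sigma)$. The underlying object of $A^\sigma$ is the fibre of $1-\sigma\colon A\to A$. The unit of $A^\sigma$ induces a map of algebras $j_\sigma\colon R\to R^\sigma$.

\begin{proposition}\label{circle}
Let $x\in H^1R=\Hom(P,k)$ vanish on $N$, and suppose that $x(\sigma)\neq0$. Then $j_\sigma(x)\neq0$ and $\phi(x)\neq0$.
\end{proposition}
\begin{proof}
We have $j_\sigma(x)=\tilde\eta\circ x$, where $\tilde\eta\colon\one\to A^\sigma$ is a lift of the unit $\one\to A$. Any other lift differs from $\tilde\eta$ by the image of a map $v\colon\one\to A[-1]$, that is, of a class $v\in\hat H^{-1}(N)$. Now $v\circ x=v\cdot x|_N=0$. So $\tilde\eta\circ x$ does not depend on the lift. Whether it vanishes is therefore a question about the triangulated category $\stmod(kP)$, and we may decide it in the standard model.

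There $R_{P/N}=k^{tN}$. The homotopy fixed points of $\Z$ on $C^*BN$ are $C^*B\Gamma$, where $\Gamma=P\times_{P/N}\Z$ and $1\in\Z$ maps to $\sigma$. By the five lemma, $C^*B\Gamma\to R^\sigma$ is an isomorphism on $H^1$. It identifies $j_\sigma(x)$ with the composite $\Gamma\to P\xrightarrow{x}k$, which is non-zero. This proves the first claim.

We return to the model $\C$. Since $\sigma$ acts trivially on $H^0R_{P/N}=k$, there is an exact sequence
\[ 0\longrightarrow k\longrightarrow H^1R^\sigma\longrightarrow H^1R_{P/N}. \]
Taking homotopy fixed points of $k\to R_{P/N}$ gives a map of algebras $C^*(S^1)\to R^\sigma$, which maps $H^1(S^1;k)$ isomorphically onto the line on the left. Hence $\phi$ is injective on this line. The class $j_\sigma(x)$ lies in it, because $x|_N=0$. We conclude that $j_\sigma(\phi(x))=\phi(j_\sigma(x))\neq0$.
\end{proof}

\begin{corollary}\label{bijective}
If $|P|\geq p^2$, then $\phi$ is bijective on $H^1R$.
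\end{corollary}
\begin{proof}
Let $x\colon P\to\F_p$ be a non-zero homomorphism. Its kernel $N$ is non-trivial. The line $kx$ is the kernel of $H^1R\to H^1R_{P/N}$, so it is stable under $\phi$. By Proposition~\ref{circle}, $\phi$ maps it onto itself. These lines span $H^1R$, so $\phi$ is surjective.
\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of Theorem~\ref{local}]
By Propositions~\ref{subgroup} and~\ref{recognition}, it is enough to show that $\phi$ is bijective on $H^1R_{G/P}$. For $|P|\geq p^2$ this is Corollary~\ref{bijective}. So let $|P|=p$, and choose a subgroup $P'\leq G$ of order $p^2$ containing $P$.

If $P'$ is elementary abelian, then $H^1R_{G/P'}\to H^1R_{G/P}$ is surjective and commutes with $\phi$, and we are done.

If $P'$ is cyclic, then $\C_{G/P'}\simeq\St(\pi')$ by the case already treated. The group $\pi'$ is cyclic, because $H^1(\pi';k)$ has dimension one. Balmer and Carlson \cite{BC} have shown that every separable commutative ring object in the stable module category of a cyclic $p$-group over $k$ is a permutation algebra $k^X$. We apply this, together with Theorem~\ref{ramzi}(i), to the algebra $A_{G/P}$ in $\C_{G/P'}$. It follows that $R_{G/P}$ is equivalent to a finite product of algebras $k^{tK}$ with $K\leq\pi'$. On $H^1k^{tK}=H^1(K;k)$ the operation $\phi$ is bijective.
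\end{proof}

\section{Secondary multiplication}\label{ssecondary}

Let $\C$ be a model for $G$, where $p^2$ divides $|G|$. By Theorems~\ref{geometric} and~\ref{local}, there is a functor $X\mapsto B_X$ from the orbits $G/P$, with $P$ a non-trivial $p$-subgroup, to spaces, together with natural geometric structures
\[ C^*B_X\longrightarrow R_X. \]
Each $B_X$ is the classifying space of a $p$-group. For the standard model, $B_X$ is the homotopy orbit space $X_{hG}$, by the uniqueness in Theorem~\ref{geometric}. The goal of this section is the following.

\begin{theorem}\label{diagram}
Let $\Orb$ be a full subcategory of the orbit category of $G$ whose objects have the form $G/E$, with $E$ an elementary abelian $p$-subgroup of order greater than $2$. Then the restriction of $B$ to $\Orb$ is equivalent to the functor $X\mapsto X_{hG}$.
\end{theorem}

\subsection{The class of the diagram}
By an $\Orb$-module we mean a functor from $\Orb^{\op}$ to $k$-vector spaces, or equivalently a module over the finite dimensional category algebra of $\Orb$. Forgetting the multiplication, we regard $X\mapsto R_X$ as an object $V$ of the derived $\infty$-category of $\Orb$-modules. The $\Orb$-modules $H^nV\colon G/E\mapsto\hat H^n(E)$ are the same for all models. The truncation of $V$ to the degrees $0$ and $1$ is determined by them and by a class
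\[ \kappa(\C)\in\Ext^2_{\Orb}(H^1V,H^0V). \]
We will express this class as a Massey product. Choose an exact sequence
\[ F_2\xrightarrow{\ b\ }F_1\xrightarrow{\ a\ }F_0\longrightarrow H^1V\longrightarrow0 \]
in which each $F_i$ is a finite direct sum of representable modules $k[\Orb(-,X)]$.

For a bounded complex $F$ of such sums, let $A(F)\in\C$ be the object characterised by
\begin{equation}\label{weighted}
\Map_\C(T,A(F))\simeq\Map_{\Orb}\bigl(F,\,X\mapsto\hom(T,A_X)\bigr)\qquad\text{for }T\in\C.
\end{equation}
By the Yoneda lemma $A(k[\Orb(-,X)])=A_X$, and the other $A(F)$ exist because $\C$ is stable. The functor $F\mapsto A(F)$ is contravariant, $k$-linear and exact. Taking $T=\one[-n]$ gives
\[ \Hom(\one[-n],A(F_i))=\Hom_{\Orb}(F_i,H^nV). \]
In particular, the augmentation $F_0\to H^1V$ corresponds to a map $u$, and we obtain a sequence
\begin{equation}\label{sequence}
\one[-1]\xrightarrow{\ u\ }A(F_0)\xrightarrow{\ a^*\ }A(F_1)\xrightarrow{\ b^*\ }A(F_2)
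\end{equation}
in $\stmod(kG)$ whose consecutive composites vanish. The objects $A(F_i)$ are permutation modules, and $a^*$ and $b^*$ are matrices whose entries are linear combinations of maps induced by maps of $G$-sets. So the sequence \eqref{sequence} is the same for all models.

\begin{proposition}\label{contains}
Up to a sign which is independent of $\C$, the Massey product
\[ \langle b^*,a^*,u\rangle\subseteq\Hom_{\Orb}(F_2,H^0V) \]
contains a cocycle representing $\kappa(\C)$.
\end{proposition}
\begin{proof}
Represent $V$ by a complex of $\Orb$-modules. Lift the augmentation to a map $v_0$ from $F_0$ to the cocycles in $V^1$. Then $v_0a$ takes values in the coboundaries, so $v_0a=dv_1$ for some $v_1\colon F_1\to V^0$. The map $v_1b$ takes values in the cocycles of $V^0$, and by definition the induced map $F_2\to H^0V$ represents $\kappa(\C)$.

Let $K$ be the cone of $a$, that is, the complex $F_1\to F_0$. Up to the sign involved in shifting $V$, the pair $(v_0,v_1)$ is a chain map $v\colon K\to V[1]$. Moreover $b$ defines a chain map $\beta\colon F_2[1]\to K$, and $v\beta$ is the cocycle just described. Applying $A(-)$ gives an exact triangle
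\[ A(F_1)[-1]\longrightarrow A(K)\longrightarrow A(F_0)\xrightarrow{\ a^*\ }A(F_1). \]
Under \eqref{weighted}, $v$ corresponds to a lift $\tilde u\colon\one[-1]\to A(K)$ of $u$. The map $\beta^*$ extends $b^*[-1]$, and $v\beta$ corresponds to $\beta^*\tilde u$. This is an element of the Massey product.
\end{proof}

\subsection{The indeterminacy}
The assumption $|E|>2$ enters only through the next statement.

\begin{proposition}\label{zeroindet}
Let $X$ be a finite $G$-set, and let $E\leq G$ be a $p$-subgroup of order greater than $2$. Then every composite
\[ k[-1]\longrightarrow k^X\longrightarrow k^{G/E}[-1] \]
in $\stmod(kG)$ is zero.
\end{proposition}
\begin{proof}
By adjunction, the composite corresponds to an endomorphism of $k[-1]=\Omega k$ in $\stmod(kE)$ which factors through $k^X$. The stable endomorphism ring of $\Omega k$ is $k$. So if the composite is non-zero, then $\Omega k$ is a direct summand of a permutation $kE$-module. Transitive permutation modules of a $p$-group are indecomposable, so by the Krull--Schmidt theorem the dimension of $\Omega k$ is a power of $p$. But this dimension is $|E|-1$, which forces $|E|=2$.
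\end{proof}

\begin{corollary}\label{kappa}
The class $\kappa(\C)$ is the same for all models $\C$ for $G$.
\end{corollary}
\begin{proof}
For the sequence \eqref{sequence}, the second summand of the indeterminacy \eqref{indet} vanishes by Proposition~\ref{zeroindet}. The first summand consists of the coboundaries in $\Hom_{\Orb}(F_2,H^0V)$. By Proposition~\ref{contains}, the Massey product is therefore exactly the set of cocycles representing $\pm\kappa(\C)$. It depends only on the triangulated category $\stmod(kG)$.
\end{proof}

\subsection{End of the proof}
\begin{proof}[Proof of Theorem~\ref{diagram}]
Let $B'$ be the diagram belonging to the standard model. Let $L$ and $L'$ be the truncations of $C^*(B;\F_p)$ and $C^*(B';\F_p)$ to the degrees $0$ and $1$. These are objects of the bounded derived category of finite dimensional $\Orb$-modules over $\F_p$. The geometric structures identify $L\otimes k$ with the truncation of $V$ to the degrees $0$ and $1$, and likewise for $L'$. So $L\otimes k\simeq L'\otimes k$ by Corollary~\ref{kappa}.

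The Noether--Deuring argument now gives $L\simeq L'$. Indeed, morphism spaces are finite dimensional and commute with extension of scalars, so $L$ and $L'$ become isomorphic over an extension of $\F_p$ of some finite degree $m$. Restricting scalars gives $L^{\oplus m}\simeq L'^{\oplus m}$, and the Krull--Schmidt theorem applies.

Dually, we obtain an equivalence between the $\Orb$-diagrams
\[ \tau_{\leq1}C_*(B;\F_p)\qquad\text{and}\qquad\tau_{\leq1}C_*(B';\F_p) \]
of chain complexes, truncated to homological degrees at most $1$. On $H_0$, which is the constant diagram $\F_p$, it is given by a non-zero scalar on each connected component of $\Orb$. After rescaling, we may assume that it commutes with the augmentations to $\F_p$.

It remains to recover $B$ from these data. If $E$ has rank $r$, then $\pi=\pi_1B_{G/E}$ has order $p^r$, and $H^1(\pi;k)\cong H^1(E;k)$ has dimension $r$. So $\pi$ is elementary abelian. Consequently, the Hurewicz map
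\[ B_X\longrightarrow\Omega^\infty\tau_{\leq1}C_*(B_X;\F_p) \]
is an equivalence onto the component of augmentation $1$, and it is natural in $X$. The same holds for $B'$. Hence $B\simeq B'$.
\end{proof}

\section{Proof of the main theorem}\label{sproof}

\subsection{Descent}
For the standard model, the following proposition is due to Mathew \cite[\S9]{Mathew}. His argument applies to every model.

\begin{proposition}\label{descent}
Let $\Orb$ be the category of all orbits $G/E$, with $E$ a non-trivial elementary abelian $p$-subgroup. For every model $\C$ for $G$, the functor
\[ \C\longrightarrow\lim_{X\in\Orb^{\op}}\C_X \]
is an equivalence of $k$-linear symmetric monoidal $\infty$-categories.
\end{proposition}
\begin{proof}
Let $\Orb_+$ be obtained from $\Orb$ by adding the free orbit, and let $U$ be the disjoint union of the objects of $\Orb_+$. By Carlson's theorem \cite{Carlson}, the trivial module is a direct summand of a module filtered by modules induced from elementary abelian $p$-subgroups. So $\one$ lies in the thick subcategory generated by $A_U$. This is a statement about the homotopy category, and therefore it holds in $\C$.

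Put $\mathcal{M}(X)=\Mod_{A_X}(\Ind\C)$. Since $A_U$ generates the unit ideal, modules satisfy descent along $\one\to A_U$ \cite[Prop.~3.22]{Mathew}. In other words, $\Ind\C$ is the limit of the cosimplicial category $\mathcal{M}(U^{\bullet+1})$.

As $\mathcal{M}$ takes disjoint unions to products, it extends to a functor on $G$-spaces which takes colimits to limits. The realisation of $U^{\bullet+1}$ and the colimit of the orbits in $\Orb_+$ are equivalent $G$-spaces: for both, the $K$-fixed points are contractible if $K$ is an elementary abelian $p$-subgroup, and empty otherwise. So $\Ind\C$ is the limit of $\mathcal{M}$ over $\Orb_+^{\op}$. The category $\mathcal{M}(G/1)$ is zero, and no object of $\Orb$ maps to $G/1$. Hence this diagram is the right Kan extension of its restriction to $\Orb^{\op}$, and the free orbit can be omitted.

Finally we pass to dualisable objects, which commutes with limits. The categories $\C$ and $\C_X$ are idempotent complete and all their objects are dualisable. So they are the subcategories of dualisable objects in $\Ind\C$ and in $\mathcal{M}(X)=\Ind\C_X$.
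\end{proof}

\subsection{Odd primes}
\begin{proof}[Proof of Theorem~\ref{main} for odd $p$]
Let $\Orb$ be as in Proposition~\ref{descent}. The geometric structures give a map of $\Orb^{\op}$-diagrams of $k$-linear symmetric monoidal $\infty$-categories
\[ \Fun(B_X,\Perf(k))\simeq\Perf(C^*B_X)\longrightarrow\Perf(R_X)\simeq\C_X. \]
By Theorem~\ref{local} and the uniqueness of geometric structures, each of these functors is the Verdier quotient by the thick subcategory generated by the regular representation of $\pi_1B_X$. By the universal property of this quotient, the diagram $X\mapsto\C_X$ is determined by the diagram $B$.

Since $p$ is odd, Theorem~\ref{diagram} applies to $\Orb$. So the diagram $X\mapsto\C_X$ is equivalent to the one for the standard model. Taking limits, we obtain $\C\simeq\St(G)$ from Proposition~\ref{descent}.
\end{proof}

\subsection{Finite $2$-groups}
\begin{proof}[Proof of Theorem~\ref{main} for $2$-groups]
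By Theorem~\ref{local} we have $\C\simeq\St(\pi)$, where $B\pi=B_{G/G}$ and $|\pi|=|G|$. We must show that $\pi\cong G$.

Suppose first that $G$ has a normal subgroup $N\cong C_2\times C_2$, and put $Q=G/N$. We apply Theorem~\ref{diagram} to the category with the single object $G/N$, whose automorphism group is $Q$. This gives
\[ (B_{G/N})_{hQ}\simeq\bigl((G/N)_{hG}\bigr)_{hQ}\simeq BG. \]
The $Q$-invariant map $G/N\to G/G$ induces a map $(B_{G/N})_{hQ}\to B\pi$, and hence a homomorphism $\rho\colon G\to\pi$.

Let $x\in H^1(\pi;k)=H^1R_{G/G}$ satisfy $\rho^*x=0$. By naturality of the geometric structures, $x$ maps to zero in the cohomology of $(R_{G/N})^{hQ}$. So it maps to zero in $H^1R_{G/N}$, and $j_\sigma(x)=0$ for every $\sigma\in Q$. Now regard $x$ as a homomorphism $G\to k$, by means of the given equivalence $\Ho\C\simeq\stmod(kG)$. The first statement says that $x$ vanishes on $N$. By Proposition~\ref{circle}, the second says that $x(\sigma)=0$ for all $\sigma$. Hence $x=0$. A homomorphism of $p$-groups which is injective on $H^1$ is surjective, so $\rho$ is an isomorphism.

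If $\pi$ has a normal subgroup $C_2\times C_2$, we exchange the roles of the two groups. Indeed, $\St(G)$ is a model for $\pi$, and by Theorem~\ref{geometric} the group attached to this model is $G$.

In the remaining case, each of $G$ and $\pi$ is cyclic, generalised quaternion, semidihedral or dihedral \cite[Thm.~5.4.10]{Gorenstein}. For these four families, the pair $(\dim H^1,\dim H^3)$ equals $(1,1)$, $(2,1)$, $(2,2)$ and $(2,4)$ respectively. Since $G$ and $\pi$ have the same order and isomorphic Tate cohomology, they are isomorphic.
\end{proof}

\begin{remark}\label{remtwo}
Let $p=2$, and let $G$ be any finite group of order divisible by $4$. Theorem~\ref{local} and Proposition~\ref{descent} still show that every model is a limit of standard models of elementary abelian groups. However, Proposition~\ref{zeroindet} fails for $E=C_2$, because $\hat H^1(C_2)$ contains a unit. So our Massey product need not determine how the subgroups of order $2$ are attached in this limit. This is the only step of the proof for odd primes that does not carry over.
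\end{remark}

\subsection{Recovering the group}
\begin{proof}[Proof of Corollary~\ref{tannaka}]
We regard $\C=\St(H)$ as a model for $G$. The stable module category vanishes exactly when $p$ does not divide the order of the group. So we may assume that $p$ divides both $|G|$ and $|H|$.

(i) If both Sylow subgroups have order $p$, there is nothing to prove. By symmetry we may therefore assume that a Sylow subgroup $S$ of $G$ has order at least $p^2$. Theorem~\ref{main}, applied to the model $\C_{G/S}$ for $S$, gives $R_{G/S}\simeq k^{tS}$. By Theorem~\ref{geometric}, the map
\[ k^{tH}=R_{G/G}\longrightarrow R_{G/S}\simeq k^{tS} \]
is induced in non-negative degrees by a map $BS\to BH^\wedge_p$. Every such map comes from a homomorphism $\rho\colon S\to H$ \cite[Prop.~2.1]{BLO}.

Up to isomorphisms of source and target, $\rho^*$ is the restriction $H^*(G;k)\to H^*(S;k)$. So it is a finite map of rings, by the Evens--Venkov theorem. If the kernel of $\rho$ contained a subgroup $C$ of order $p$, then $H^*(C;k)$ would be finitely generated over $H^*(H;k)$ acting through $k$, which is absurd. Thus $S$ embeds in $H$. In particular $p^2$ divides $|H|$, and the same argument embeds a Sylow subgroup of $H$ in $G$.

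(ii) If $p^2$ divides $|G|$, then $k^{tG}\simeq k^{tH}$ by Theorem~\ref{main}, and so $BG^\wedge_p\simeq BH^\wedge_p$ by Theorem~\ref{geometric}. Otherwise both Sylow subgroups have order $p$, by (i). Then $BG^\wedge_p\simeq B(C_p\rtimes C_e)^\wedge_p$, where $C_e$ acts faithfully and $2e-1$ is the least positive degree in which $\hat H^*(G)$ is non-zero. The same holds for $H$, with the same $e$. Finally, the fusion system of a finite group is determined by its $p$-completed classifying space \cite{BLO}.
\end{proof}

\begin{thebibliography}{GMR22}

\bibitem[Bal15]{Balmer}
P.~Balmer, \emph{Stacks of group representations}, J. Eur. Math. Soc. \textbf{17} (2015), 189--228.

\bibitem[BC18]{BC}
P.~Balmer and J.~F. Carlson, \emph{Separable commutative rings in the stable module category of cyclic groups}, Algebr. Represent. Theory \textbf{21} (2018), 399--417.

\bibitem[BK72]{BK}
A.~K. Bousfield and D.~M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Mathematics, vol.~304, Springer-Verlag, 1972.

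\bibitem[BKS04]{BKS}
D.~Benson, H.~Krause, and S.~Schwede, \emph{Realizability of modules over Tate cohomology}, Trans. Amer. Math. Soc. \textbf{356} (2004), 3621--3668.

\bibitem[BLO03]{BLO}
C.~Broto, R.~Levi, and B.~Oliver, \emph{Homotopy equivalences of $p$-completed classifying spaces of finite groups}, Invent. Math. \textbf{151} (2003), 611--664.

\bibitem[BRW22]{BRW}
S.~Balchin, C.~Roitzheim, and J.~Williamson, \emph{Tensor-triangular rigidity in chromatic homotopy theory}, arXiv preprint, 2022.

\bibitem[Car00]{Carlson}
J.~F. Carlson, \emph{Cohomology and induction from elementary abelian $p$-subgroups}, Q. J. Math. \textbf{51} (2000), 169--181.

\bibitem[DS18]{DS}
I.~Dell'Ambrogio and B.~Sanders, \emph{A note on triangulated monads and categories of module spectra}, C. R. Math. Acad. Sci. Paris \textbf{356} (2018), 839--842.

\bibitem[GMR22]{GMR}
D.~Garc\'ia-Lucas, L.~Margolis, and \'A.~del R\'io, \emph{Non-isomorphic $2$-groups with isomorphic modular group algebras}, J. Reine Angew. Math. \textbf{783} (2022), 269--274.

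\bibitem[Gor80]{Gorenstein}
D.~Gorenstein, \emph{Finite groups}, second ed., Chelsea, New York, 1980.

\bibitem[Lan08]{Langer}
M.~Langer, \emph{Secondary multiplication in Tate cohomology of certain $p$-groups}, arXiv preprint, 2008.

\bibitem[Lan14]{Langer2}
M.~Langer, \emph{Secondary multiplication in Tate cohomology of generalized quaternion groups}, Homology Homotopy Appl. \textbf{16} (2014), 27--47.

\bibitem[Lur11]{Lurie}
J.~Lurie, \emph{Derived algebraic geometry XIII: Rational and $p$-adic homotopy theory}, preprint, 2011.

\bibitem[Man01]{Mandell}
M.~A. Mandell, \emph{$E_\infty$ algebras and $p$-adic homotopy theory}, Topology \textbf{40} (2001), 43--94.

\bibitem[Mat16]{Mathew}
A.~Mathew, \emph{The Galois group of a stable homotopy theory}, Adv. Math. \textbf{291} (2016), 403--541.

\bibitem[May70]{May}
J.~P. May, \emph{A general algebraic approach to Steenrod operations}, The Steenrod algebra and its applications, Lecture Notes in Mathematics, vol.~168, Springer-Verlag, 1970, pp.~153--231.

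\bibitem[Mur18]{Muro}
F.~Muro, \emph{Enhanced finite triangulated categories}, arXiv:1810.10068.

\bibitem[Ram23]{Ramzi}
M.~Ramzi, \emph{Separability in homotopical algebra}, arXiv:2305.17236.

\bibitem[RR10]{RR}
J.~Rickard and R.~Rouquier, \emph{Stable categories and reconstruction}, arXiv:1008.1976.

\bibitem[RSV26]{RSV}
A.~Rizzardo, J.~Symons, and M.~Van den Bergh, \emph{New examples of non-unique enhancements for triangulated categories}, arXiv:2603.25117.

\bibitem[Sch02]{Schlichting}
M.~Schlichting, \emph{A note on $K$-theory and triangulated categories}, Invent. Math. \textbf{150} (2002), 111--116.

\bibitem[Sch07]{Schwede}
S.~Schwede, \emph{The stable homotopy category is rigid}, Ann. of Math. (2) \textbf{166} (2007), 837--863.

\bibitem[Sta65]{Stallings}
J.~Stallings, \emph{Homology and central series of groups}, J. Algebra \textbf{2} (1965), 170--181.

\end{thebibliography}
\end{document}
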